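\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BD}{\mathbb{D}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\Fp}{\mathfrak{p}}
\newcommand{\Fq}{\mathfrak{q}}
\DeclareMathOperator{\SO}{SO}
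\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Sup-norms on orthogonal Shimura varieties]{Sup-norms of Hecke Eigenforms on Orthogonal Shimura Varieties in the Weight Aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain a power saving in the weight for the sup-norm, on compact sets, of every holomorphic Hecke eigenform on a Shimura variety of orthogonal type $(n,2)$. The dimension is arbitrary and no bound towards the Ramanujan conjecture is assumed.
\end{abstract}
\maketitle

\section{Introduction}

An $L^2$-normalised holomorphic form of weight $k$ on a Shimura variety of dimension $d$ is $O(k^{\frac d2})$ on compact sets, and the sup-norm problem asks for a smaller exponent when the form is a Hecke eigenform. In the eigenvalue aspect the corresponding problem was solved for arithmetic surfaces by Iwaniec--Sarnak \cite{IS95}, for $\mathrm{Sp}_4$ by Blomer--Pohl \cite{BP16}, for $\mathrm{PGL}_n$ by Blomer--Maga \cite{BM16} and for a large class of quasi-split groups by Marshall \cite{Mar14}. In the weight aspect, curves have been treated by Xia \cite{Xia07}, Das--Sengupta \cite{DS15} and Khayutin--Steiner \cite{KS20}. For Siegel modular forms there is work of Cogdell--Luo \cite{CL11} on the Bergman kernel, of Blomer \cite{Blo15} on lifts, and of Das--Krishna \cite{DK24}, who amplify in degree two.

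This paper deals with the groups $\SO(n,2)$. To our knowledge no power saving valid for all eigenforms has appeared for any $n\ge4$. Let $F$ be a totally real field of degree $g$ and let $n\ge2$. Let $V$ be a quadratic space over $F$ which has signature $(n,2)$ at a non-empty set $\Sigma$ of real places and is positive definite at the others. Let $X$ be a Shimura variety of arbitrary level attached to $\SO(V)$. Its dimension is $d=n|\Sigma|$. We put
$$
\delta=\frac{1}{72\,g\,2^{n}}.
$$

\begin{thm}\label{thm:sup}
Let $\Omega\subseteq X$ be compact and let $f$ be an $L^2$-normalised holomorphic Hecke eigenform of weight $k\ge2$ on $X$. Then
$$
\sup_{x\in\Omega}|f(x)|\ll_{X,\Omega}k^{\frac d2-\delta}(\log k)^{\frac12}.
$$
\end{thm}

Here $|f(x)|$ is the pointwise Petersson norm. If $V$ is anisotropic, for instance if $|\Sigma|<g$, then $X$ is compact and we may take $\Omega=X$. Theorem \ref{thm:sup} comes from the following estimate, which is uniform in the weight and does not require holomorphy.

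\begin{thm}\label{thm:mass}
Let $\Omega\subseteq X$ be compact and let $f$ be an $L^2$-normalised Hecke eigenform of any weight on $X$, not necessarily holomorphic. For $x\in\Omega$ and $0<\eta\le1$ the ball $B(x,\eta)$ satisfies
$$
\int_{B(x,\eta)}|f|^2\ll_{X,\Omega}\eta^{4\delta}\log\frac2\eta.
$$
\end{thm}

Let us explain the exponent $\frac d2$ and the difficulty in lowering it. For compact $X$ of neat level the space of holomorphic forms of large weight $k$ has dimension $\asymp k^d$, so $k^{\frac d2}$ is attained by some form. An amplifier improves on this at points which are nearly fixed by few Hecke correspondences. For $F=\BQ$, however, a rational negative plane is fixed by the rational points of a definite group $\SO(n)$. About $p^{n-2}$ of its $p^n$ Hecke neighbours at $p$ then fall into a fixed finite subset of $X$, whereas a tempered eigenvalue is only $O(p^{\frac n2})$. Thus the usual count gains nothing once $n\ge4$. Large subgroups cause a related difficulty in the work of Shem-Tov--Silberman \cite{SS24} on hyperbolic $4$-manifolds. Nor can one restrict to tempered eigenvalues, as the lifts of Oda \cite{Oda77} show.

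We show that all relevant correspondences lie in boundedly many cosets of a definite orthogonal subgroup $H$, and we subtract from the Hecke operator of $\SO(V)$ the one of $H$. Although each operator may be large, the first and second differences have square-root size (Lemma \ref{lem:step}). Together with self-adjointness on the compact quotient of $H$, this forces $f$ to have at least a constant times as much mass next to an $H$-orbit as on it, whatever the eigenvalue is (Proposition \ref{prop:local}). We then add up the masses belonging to different primes. This geometric form of amplification is that of Bourgain--Lindenstrauss \cite{BL03} and Silberman--Venkatesh \cite{SV19}. We find $H$ by a gap principle in the spirit of \cite{BM16}. The spectral theory of a large subgroup also enters the amplification of Nelson \cite{Nel23}, and Hecke eigenfunctions on a pair of orthogonal groups were studied by Murase--Sugano \cite{MS94}.

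\begin{cor}\label{cor:main}
Suppose that $X$ is compact. For $f$ as in Theorem \ref{thm:sup} and $2<q\le\infty$ we have
$$
\|f\|_q\ll_{X,\epsilon}k^{(\frac d2-\delta)(1-\frac2q)+\epsilon}.
$$
Moreover every weak limit of the measures $|f|^2\,d\mathrm{vol}$ vanishes on Borel sets of Hausdorff dimension less than $4\delta$, and in particular on the set of CM points.
\end{cor}

We have not tried to optimise $\delta$. For non-compact $X$ we make no claim about the size of $f$ in the cusps.

\section{Notation and Preliminaries}

Implied constants may depend on $X$ and $\Omega$, but not on the form, its weight, the radius $\eta$ or the primes involved. We write $\CO$ for the integers of $F$, $\BA_f$ for its finite adeles, $\beta$ for the bilinear form of $V$, and $G=\SO(V)$. On $V_\BR=V\otimes_\BQ\BR=\prod_\sigma V_\sigma$ we use the form $(v,w)=\Tr_{F/\BQ}\beta(v,w)$, and we set $G_\infty=\prod_\sigma\SO(V_\sigma)$.

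For $\sigma\in\Sigma$ let $\BD_\sigma$ be the set of oriented negative planes in $V_\sigma$. Equivalently it is the set of lines $\BC w\subset V_\sigma\otimes\BC$ with $\beta(w,w)=0>\beta(w,\overline w)$. Put $\BD=\prod_{\sigma\in\Sigma}\BD_\sigma$, with an invariant Riemannian metric; points in different components are at infinite distance. Let $\omega$ be the tensor product of the tautological line bundles, with the metrics $-\beta(w,\overline w)$.

Fix an $\CO$-lattice $L\subset V$ with $\beta(L,L)\subseteq\CO$ and an open subgroup $U$ of its stabiliser in $G(\BA_f)$. Then
$$
X=G(F)\backslash(\BD\times\CG),\qquad\CG=G(\BA_f)/U.
$$
An element $y=\xi U$ of $\CG$ determines the lattice $L_y=\xi L$. A \emph{form of weight $k$} is a $G(F)$-invariant section of $\omega^k$ on $\BD\times\CG$ which is square-integrable on $X$.

\begin{lem}\label{lem:mean}
For $k\ge1$, a holomorphic section $f$ of $\omega^k$ on $\BD$ and $z\in\BD$ we have
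$$
|f(z)|^2\ll k^d\int_{B(z,k^{-1/2})}|f|^2.
$$
\end{lem}

\begin{proof}
By homogeneity we may fix $z$. Choose local coordinates $w$ centred at $z$ and a holomorphic frame $s$ of $\omega$ with $\log|s|=O(|w|^2)$. Then $|s|^k\asymp1$ for $|w|\ll k^{-\frac12}$. Now apply the mean value inequality to $f/s^k$.
\end{proof}

Next we recall Kneser's neighbours. Let $p$ be an odd prime and $W$ a non-degenerate quadratic space of dimension $r\le n+2$ over $\BQ_p$. Let $\CX(W)$ be the set of unimodular lattices in $W$, and assume it is not empty. The group $\SO(W)$ acts transitively on it. We call $x,y\in\CX(W)$ \emph{neighbours}, and write $x\sim y$, if $[x:x\cap y]=p$. The neighbours of $x$ correspond bijectively to the isotropic lines $a\subset x/px$ by
\begin{equation}\label{eq:neighbour}
x^a=\{w\in x:\beta(w,v)\in p\BZ_p\}+\BZ_p\,p^{-1}v,
\end{equation}
where $v\in x$ is any lift of a generator of $a$ with $\beta(v,v)\in p^2\BZ_p$; see \cite[Chapter 3]{CL19}. The first summand in \eqref{eq:neighbour} is $x\cap x^a$, and the image of $px^a$ in $x/px$ is $a$. The number of neighbours is $O(p^{r-2})$, and for $r\ge3$ it is $p^{r-2}(1+O(p^{-1}))$.

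\begin{lem}\label{lem:common}
Let $a\ne b$ be isotropic lines in $x/px$. Then $[x^a:x^a\cap x^b]=p^2$. The lattices $x^a$ and $x^b$ have exactly $p+1$ common neighbours if $a\perp b$, and otherwise $x$ is their only common neighbour.
\end{lem}

\begin{proof}
We use Hensel's lemma to split off hyperbolic planes from $x$, and omit the complement from the notation. If $a\not\perp b$, the lines lift to a hyperbolic pair $v,w$, and
$$
x^a=\langle p^{-1}v,pw\rangle,\qquad x^b=\langle pv,p^{-1}w\rangle.
$$
If $a\perp b$, there are mutually orthogonal hyperbolic pairs $v,v'$ and $w,w'$ with
$$
x^a=\langle p^{-1}v,w'\rangle+\langle pv',w\rangle,\qquad
x^b=p\langle p^{-1}v,w'\rangle+p^{-1}\langle pv',w\rangle.
$$
So $x^a/(x^a\cap x^b)$ is $\BZ/p^2$ in the first case and $(\BZ/p)^2$ in the second.

For a common neighbour $y$ the lattice $y\cap x^a\cap x^b$ has index at most $p^2$ in $y$. Comparing volumes, it equals $x^a\cap x^b$. Hence $y\cap x^a$, which determines $y$, lies strictly between $x^a\cap x^b$ and $x^a$. This leaves one possibility in the first case and $p+1$ in the second. In the second case they all occur: $\GL_2(\BZ_p)$, acting on $\langle p^{-1}v,w'\rangle$ and dually on $\langle pv',w\rangle$, fixes $x^a$ and $x^b$ and permutes the possibilities transitively.
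\end{proof}

Fix a finite set $S$ of primes of $F$, regarded as part of the datum $X$, such that each $\Fp\notin S$ is odd, $L_\Fp$ is unimodular and $U=\SO(L_\Fp)\times U^\Fp$. For such a prime of degree one, unramified over $\BQ$, we have $\CG=\CG^\Fp\times\CX(V_\Fp)$. Summation over the neighbours in the last factor defines a self-adjoint Hecke operator $T_\Fp$ on forms of weight $k$.

\begin{defn}
A \emph{Hecke eigenform} is a form which is an eigenfunction of all these operators $T_\Fp$.
\end{defn}

An eigenform of the full unramified Hecke algebra is of course a Hecke eigenform in this sense.

Finally let $z\in\BD$. We view $z$ as a maximal negative subspace of $V_\BR$ and write $P$ for the orthogonal projection onto it. The majorant $\|v\|^2=(v,v)-2(Pv,Pv)$ is a Euclidean norm. The stabiliser $K_z\subset G_\infty$ preserves this norm and commutes with $P$. It acts on $z$ through the commutative group $\SO(2)^\Sigma$. For $0<\eta\le1$ we put
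$$
N(v)=\|v\|+\eta^{-1}\|Pv\|,\qquad\CK=\{\kappa\in G_\infty:\dist(\kappa z,z)\le2\eta\}.
$$
By the Cartan decomposition each element of $\CK$ is within $O(\eta)$ of an element of $K_z$ in operator norm. Hence for $\kappa,\kappa'\in\CK$ and $v\in V_\BR$ we have
\begin{equation}\label{eq:kappa}
\|\kappa^{\pm1}\|\le1+O(\eta),\qquad N(\kappa v)\ll N(v),\qquad N\big((\kappa\kappa'-\kappa'\kappa)v\big)\ll\|v\|.
\end{equation}

\section{Proof of Theorems}

Theorem \ref{thm:sup} follows from Lemma \ref{lem:mean} and Theorem \ref{thm:mass} with $\eta=k^{-\frac12}$, since a ball of radius at most $1$ centred above $\Omega$ maps to $X$ with bounded multiplicity. The first part of Corollary \ref{cor:main} follows from $\|f\|_q\le\|f\|_2^{2/q}\|f\|_\infty^{1-2/q}$. For the second part, the bound of Theorem \ref{thm:mass} for open balls passes to weak limits, and one sums it over a cover by small balls.

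It remains to prove Theorem \ref{thm:mass}. After shrinking $U$ and enlarging $S$ we may assume that $G(F)$ acts freely on $\BD\times\CG$. After replacing $(L,U)$ by one of finitely many pairs $(\xi L,\xi U\xi^{-1})$, we may assume that $x$ is represented by $(z,U)$ with $z$ in a fixed compact subset of $\BD$. We may also assume that $\eta$ is sufficiently small.

The proof has three parts. The first is an inequality at a single prime. In the second we construct the subgroup $H$ and count the rational isometries which nearly fix $z$. In the third we sum over the primes.

\subsection{Propagating mass to the neighbours}\label{sec:local}

Let $p$ be a sufficiently large prime. Let $W=W_0\oplus W_1$ be an orthogonal sum of quadratic spaces over $\BQ_p$, both containing unimodular lattices, with $\dim W=n+2$ and $\dim W_0\le n$. Fix $x_1\in\CX(W_1)$ and an orthogonal basis of $x_1$. Adjoining these basis vectors to $W_0$ one at a time gives a chain of spaces from $W_0$ to $W$. Adjoining them to lattices embeds each set $\CX(W')$ of the chain in the next one, and two lattices are neighbours if and only if their images are. In particular we identify $x\in\CX(W_0)$ with $x\oplus x_1$.

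Let $\Gamma$ be a countable group acting on $W_0$ by isometries and trivially on $W_1$. Suppose that $\Gamma$ also acts on a manifold $Y$, preserving a measure and a Hermitian line bundle, and that the action on $Y\times\CX(W)$ is free and properly discontinuous. For $W'$ in the chain let $\CH(W')$ be the Hilbert space of $\Gamma$-invariant sections on $Y\times\CX(W')$ which are square-integrable modulo $\Gamma$. We suppress the variable in $Y$.

Unfolding allows us to count pairs of lattices from either end, just as in a finite graph. Thus the neighbour operator $Tu(x)=\sum_{y\sim x}u(y)$ is self-adjoint on $\CH(W')$, and its norm is $O(p^{\dim W'-2})$. For an operator $A$ between two of these Hilbert spaces we write
$$
\partial A=TA-AT,
$$
where each $T$ is the neighbour operator of the space on which it acts. Then $\partial(AA')=(\partial A)A'+A\,\partial A'$.

\begin{lem}\label{lem:step}
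Let $W'=W''\oplus\BQ_pe$ be a step of the chain, let $r=\dim W'$ and let $\iota:\CH(W'')\to\CH(W')$ be extension by zero. Then
$$
\|\partial\iota\|\ll p^{\frac{r-2}2},\qquad\|\partial^2\iota\|\ll p^{r-2}.
$$
The section $(\partial\iota)u$ vanishes on $\CX(W'')$, and for $r\ge4$ we have $\|(\partial\iota)u\|^2\gg p^{r-2}\|u\|^2$.
\end{lem}

\begin{proof}
Define the \emph{level} of $y\in\CX(W')$ as the least $i\ge0$ with $p^ie\in y$. Since $\beta(e,e)$ is a unit, the lattices of level $0$ are those of $\CX(W'')$. The levels of neighbours differ by at most one. If $y$ has level $i\ge1$, then by \eqref{eq:neighbour} the lattice $y^a$ contains $p^{i-1}e$ if and only if $a$ is spanned by $p^ie$. So $y$ has exactly one neighbour $y^-$ of level $i-1$.

It follows that $(\partial\iota)u(y)$ equals $u(y^-)$ at level $1$ and vanishes elsewhere. A lattice of level $0$ has $\nu$ neighbours of level $1$, where $\nu$ is the number of isotropic lines not orthogonal to $e$. Hence $\|(\partial\iota)u\|^2=\nu\|u\|^2$. We have $\nu\ll p^{r-2}$, and $\nu\asymp p^{r-2}$ for $r\ge4$. This proves the statements about $\partial\iota$.

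The section $(\partial^2\iota)u=T(\partial\iota)u-(\partial\iota)Tu$ equals $\nu u$ at level $0$ and $u(y^{--})$ at level $2$, and it vanishes at higher levels. These parts have norm $O(p^{r-2}\|u\|)$.

To compute it at level $1$, we first show that if $y\sim y'$ both have level $1$, then $y^-\sim y'^-$. By Lemma \ref{lem:common}, applied at $y'$, the lattice $M=y\cap y'^-$ has index $p^2$ in $y'^-$. As $e\in y'^-$, we have $\beta(M,e)\subseteq\BZ_p$, so $M\subseteq y^-$ by \eqref{eq:neighbour}. The vector $e$ lies in $y^-\cap y'^-$ but not in $M$. Therefore $y^-\cap y'^-$ has index at most $p$ in $y'^-$. The two lattices are distinct, because $y^-$ is a neighbour of $y$ and $y'^-$ is not.

Now let $y=x^b$ have level $1$, where $x=y^-$. The neighbours of $x$ of level $0$ are the $x^a$ with $a\perp e$. By Lemma \ref{lem:common}, $x^a$ and $y$ have $p$ common neighbours other than $x$ if $a\perp b$, and none otherwise. These common neighbours have level $1$, since $x$ is the only neighbour of $y$ of level $0$. Together with the previous paragraph this gives
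\begin{equation}\label{eq:radon}
(\partial^2\iota)u(x^b)=\sum_{a\perp e}\big(p\,\mathbf 1_{a\perp b}-1\big)u(x^a).
\end{equation}
Let $Z$ be the orthogonal complement of $e$ in $x/px$. For $w\in Z$ put
$$
\Phi(w)=\sum_{a\perp e}u(x^a)\sum_{v\in a\setminus\{0\}}\exp\Big(\frac{2\pi i\beta(v,w)}p\Big).
$$
The line $b$ is spanned by a unique vector $e+w$ with $w\in Z$ and $\beta(w,w)=-\beta(e,e)$, and then \eqref{eq:radon} equals $\Phi(w)$. The function $\Phi$ is constant on the non-zero points of each line in $Z$, and each line contains at most two such $w$. By Parseval's identity
$$
\sum_{b\not\perp e}\big|(\partial^2\iota)u(x^b)\big|^2\le\frac2{p-1}\sum_{w\in Z}|\Phi(w)|^2=2p^{r-1}\sum_{a\perp e}|u(x^a)|^2.
$$
We integrate this over $\Gamma\backslash(Y\times\CX(W''))$. Each lattice has $O(p^{r-3})$ neighbours in $\CX(W'')$, so the result is $O(p^{2r-4}\|u\|^2)$.
\end{proof}

\begin{prop}\label{prop:local}
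Let $\CS$ be the set of lattices in $\CX(W)$ at distance at most $2$ from $\CX(W_0)$ in the neighbour graph. Choose $J\ge0$ lattices in $\CX(W_1)\setminus\{x_1\}$, and let $\CE$ be the set of all $x\oplus x'\in\CS$ with $x\in\CX(W_0)$ and $x'$ among the chosen lattices. Let $\phi$ be a $\Gamma$-invariant section on $Y\times\CX(W)$, square-integrable on $\Gamma\backslash(Y\times\CS)$, with $T\phi=\lambda\phi$ for some $\lambda\in\BR$. Write $u$, $\phi'$ and $\phi''$ for its restrictions to $\CX(W_0)$, $\CS\setminus(\CX(W_0)\cup\CE)$ and $\CE$. Then
$$
\|u\|^2\ll\|\phi'\|^2+Jp^{-2}\|\phi''\|^2,
$$
where the implied constant depends only on $n$.
\end{prop}

\begin{proof}
Let $\iota:\CH(W_0)\to\CH(W)$ be extension by zero. It is a product of at most $n+2$ of the isometries of Lemma \ref{lem:step}. By the Leibniz rule $(\partial\iota)v$ vanishes on $\CX(W_0)$ for every $v\in\CH(W_0)$, and
\begin{equation}\label{eq:norms}
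\|(\partial\iota)v\|\asymp p^{\frac n2}\|v\|,\qquad\|(\partial^2\iota)v\|\ll p^n\|v\|.
\end{equation}
For the lower bound, note that the term in which $\partial$ falls on the last step of the chain has support disjoint from all other terms.

We need better bounds on $\CE$. Let $x'\ne x_1$. The index $[y:y\cap y']$ is multiplicative in direct sums. Hence $|T\iota v(x\oplus x')|\le|v(x)|$. For the same reason a path of length two from $x\oplus x'$ can end at $x''\oplus x_1$ only if $x''=x$ or $x''\sim x$. By Lemma \ref{lem:common} there are at most $p+1$ paths for each such $x''$. Thus
$$
|T^2\iota v(x\oplus x')|\le(p+1)\Big(|v(x)|+\sum_{x''\sim x}|v(x'')|\Big).
$$
We have $\partial^2\iota=T^2\iota-2T\iota T+\iota T^2$, and $x$ has $O(p^{n-2})$ neighbours in $\CX(W_0)$. As $n\ge2$, we obtain
\begin{equation}\label{eq:normsE}
\|\mathbf 1_\CE(\partial\iota)v\|\le J^{\frac12}\|v\|,\qquad\|\mathbf 1_\CE(\partial^2\iota)v\|\ll J^{\frac12}p^{n-1}\|v\|.
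\end{equation}

Put $A=\|\phi'\|+J^{\frac12}p^{-1}\|\phi''\|$ and $w=(\lambda-T)u\in\CH(W_0)$. From $T\phi=\lambda\phi$ we get
\begin{equation}\label{eq:first}
\langle\phi,(\partial\iota)v\rangle=\langle w,v\rangle\qquad(v\in\CH(W_0)).
\end{equation}
Taking $v=w$ and using \eqref{eq:norms} and \eqref{eq:normsE} gives $\|w\|\ll p^{\frac n2}A$. Applying \eqref{eq:first} with $v=u$ and $v=Tu$ gives
$$
\langle\phi,(\partial^2\iota)u\rangle=\lambda\langle\phi,(\partial\iota)u\rangle-\langle\phi,(\partial\iota)Tu\rangle=\|w\|^2.
$$
The images of $\iota$ and $\partial\iota$ are orthogonal. So the contribution of $\CX(W_0)$ to the left hand side is
$$
\langle\iota u,(\partial^2\iota)u\rangle=\langle T\iota u,(\partial\iota)u\rangle=\|(\partial\iota)u\|^2.
$$
We conclude that
$$
p^n\|u\|^2\ll\|(\partial\iota)u\|^2=\|w\|^2-\langle\phi'+\phi'',(\partial^2\iota)u\rangle\ll p^n\big(A^2+A\|u\|\big).
$$
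This implies $\|u\|\ll A$.
\end{proof}

\subsection{Counting the returns}

We go back to the point $z$ and the norm $N$. Define the large parameter $\Lambda$ by
\begin{equation}\label{eq:Lambda}
\Lambda=\eta^{-4\delta},\qquad\text{that is}\qquad\eta=\Lambda^{-18g2^n}.
\end{equation}
Since $z$ lies in a fixed compact set, $L$ is generated over $\BZ$ by vectors with $\|v\|\ll1$, and every sublattice of $L$, of any rank, has Euclidean covolume $\gg1$.

Choose $v_1,v_2,\ldots\in L$ successively so that $R_i=N(v_i)$ is minimal subject to $v_i$ lying outside the $F$-span of the earlier vectors. Then $1\ll R_1\le R_2\le\cdots$. Put $\Pi_i=R_1\cdots R_i$ and $\Pi_0=1$.

\begin{lem}\label{lem:gap}
There is $0\le j\le n$ with $R_{j+1}>\Lambda^9\Pi_j$ and $\Pi_j\le\Lambda^{9(2^n-1)}$.
\end{lem}

\begin{proof}
As long as $R_{i+1}\le\Lambda^9\Pi_i$ we have $\Pi_{i+1}\le\Lambda^9\Pi_i^2$, and inductively $\Pi_{i+1}\le\Lambda^{9(2^{i+1}-1)}$. So the least $j$ with $R_{j+1}>\Lambda^9\Pi_j$ will do, provided there is one with $j\le n$. If there is none, then $\eta\,\Pi_{n+1}^g\le\Lambda^{-9g}$.

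On the other hand, in a fixed basis the vector $v_1\wedge\cdots\wedge v_{n+1}\in\bigwedge_F^{n+1}V$ has a non-zero coordinate in a fixed fractional ideal. Hence the product of its norms at the $g$ real places is $\gg1$. Each of these norms is $O(\Pi_{n+1})$. At a place in $\Sigma$ the norm is even $O(\eta\,\Pi_{n+1})$, because there $v_i$ is within $\eta R_i$ of the $n$-dimensional complement of the negative plane. So $\eta\,\Pi_{n+1}^g\gg1$, a contradiction.
\end{proof}

Fix such a $j$ and write $\Pi=\Pi_j$. Let $V_0$ be the $F$-span of $v_1,\ldots,v_j$, which may be zero, and let $L_0=L\cap V_0$. Put $\overline V=V/V_0$ and $\overline L=L/L_0$. We give $\overline V_\BR$ the two quotient norms, again written $\|\cdot\|$ and $N$.

\begin{lem}\label{lem:V0}
The form $(\cdot,\cdot)$ is positive definite on $V_{0,\BR}$, and its discriminant on $L_0$ is $O(\Pi^{2g})$. Every non-zero $\overline v\in\overline L$ satisfies
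\begin{equation}\label{eq:minima}
N(\overline v)\gg\Lambda^9\Pi,\qquad\|\overline v\|\gg\Pi^{-g}.
\end{equation}
\end{lem}

\begin{proof}
Multiplying $v_1,\ldots,v_j$ by a fixed $\BZ$-basis of $\CO$ gives a $\BQ$-basis $b_1,\ldots,b_{gj}\in L_0$ of $V_0$ with
\begin{equation}\label{eq:basis}
N(b_l)\ll\Pi,\qquad\prod_lN(b_l)\ll\Pi^g.
\end{equation}
So $L_0$ has Euclidean covolume $O(\Pi^g)$. For $v=\sum c_lb_l\in V_{0,\BR}$, Cramer's rule gives $|c_l|\ll\|v\|\prod_{l'\ne l}\|b_{l'}\|$. Hence $\|Pv\|\ll\eta\,\Pi^g\|v\|$, which is at most $\frac12\|v\|$ by \eqref{eq:Lambda} and Lemma \ref{lem:gap}. Thus $\frac12\|v\|^2\le(v,v)\le\|v\|^2$ on $V_{0,\BR}$, and the first two claims follow.

By \eqref{eq:basis} we can lift $\overline v$ to $v\in L\setminus V_0$ with $N(v)\le N(\overline v)+O(\Pi)$. As $N(v)\ge R_{j+1}$, this gives the first bound in \eqref{eq:minima}. The covolume of $L_0+\BZ v$ is $\|\overline v\|$ times that of $L_0$ and is $\gg1$, which gives the second.
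\end{proof}

In particular $V=V_0\oplus V_1$ with $V_1=V_0^\perp$. Let $H=\SO(V_0)\subset G$, and let $H_\infty\subset G_\infty$ be its group of real points. The group $H$ acts trivially on $\overline V$. So for $h\in H(\BA_f)$ the lattice $hL$ meets $V_0$ in $hL_0$ and has image $\overline L$ in $\overline V$.

\begin{lem}\label{lem:genus}
For every $h\in H(\BA_f)$ and $h_1\in H_\infty$, the space $V_0$ is spanned over $F$ by vectors $b\in hL_0$ with $N(h_1b)\ll\Pi$.
\end{lem}

\begin{proof}
We may assume $j\ge1$. The lattices $h_1(hL_0)$ and $L_0$ have the same covolume in $V_{0,\BR}$. By Minkowski's second theorem and \eqref{eq:basis}, the successive minima $\mu_1\le\cdots\le\mu_{gj}$ of the former with respect to $N$ have product $O(\Pi^g)$. For $0\ne b\in hL_0$ we have $N(h_1b)^2\ge(b,b)\ge1$, since $(b,b)$ is a positive integer. Hence $\mu_{g(j-1)+1}\ll\Pi$. Any $g(j-1)+1$ vectors of $V_0$ that are independent over $\BQ$ span it over $F$.
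\end{proof}

For a positive integer $m$ let $\CR(m)$ be the set of $\gamma\in G(F)\cap H_\infty\CK H_\infty$ for which there are $h,h'\in H(\BA_f)$ with
$$
m\gamma(hL)\subseteq h'L,\qquad m\gamma^{-1}(h'L)\subseteq hL.
$$

\begin{prop}\label{prop:returns}
Let $m=p^2q^2$ with primes $p,q\le2\Lambda$, not necessarily distinct. Then every element of $\CR(m)$ preserves $V_0$ and $V_1$, and $\CR(m)$ is contained in $O(1)$ cosets $H(F)\gamma$.
\end{prop}

\begin{proof}
Write $\gamma=h_2\kappa h_1$ with $h_1,h_2\in H_\infty$ and $\kappa\in\CK$. Let $b\in hL_0$ be one of the vectors of Lemma \ref{lem:genus}. The image of $m\gamma b$ in $\overline V$ lies in $\overline L$. It is also the image of $m\kappa h_1b$, so by \eqref{eq:kappa} its $N$-norm is $O(\Lambda^4\Pi)$. By \eqref{eq:minima} it vanishes. Hence $\gamma$ preserves $V_0$, and therefore $V_1$.

It follows that $\kappa$ preserves $V_{0,\BR}$, and that $\gamma$ and $\kappa$ induce the same map $t$ on $\overline V_\BR$. This map determines the coset $H(F)\gamma$ and satisfies
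\begin{equation}\label{eq:t}
mt^{\pm1}\overline L\subseteq\overline L,\qquad\|t^{\pm1}\|\le1+O(\eta).
\end{equation}
We regard $t$ as a rational matrix of size $s=\dim_\BQ\overline V\le g(n+2)$, and show that only $O(1)$ such matrices occur.

Let $t,t'$ be two of them. The map $m^2(tt'-t't)$ preserves $\overline L$. By the last bound in \eqref{eq:kappa} it sends a set of generators to vectors of $N$-norm $O(\Lambda^8)$. By \eqref{eq:minima} it is zero. So all the matrices $t$ commute, and they can be triangularised simultaneously over $\overline\BQ$, with diagonal entries $\chi_1(t),\ldots,\chi_s(t)$.

Fix a valuation of $\overline\BQ$ above $p$ and one above $q$. The numbers $m\chi_i(t)^{\pm1}$ are algebraic integers of degree at most $s$. Hence the list of the valuations of the $\chi_i(t)$ takes $O(1)$ values. Suppose that $t$ and $t'$ have the same list, and put $\tau=t^{-1}t'$. We claim that $\tau$ has finite order.

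The characteristic polynomial of $\tau$ has coefficients in $\BZ[\frac1{pq}]$ which are integral at $p$ and $q$, so they lie in $\BZ$. Its roots have modulus $1+O(\eta)$ by \eqref{eq:t}. It therefore belongs to a fixed finite set of polynomials. For small $\eta$ its roots must then have modulus $1$, and by Kronecker's theorem they are roots of unity. Let $\Psi$ be the product of its distinct monic irreducible factors.

Choose an orthonormal basis of $\overline V_\BR\otimes\BC$ in which $\tau$ is upper triangular. By \eqref{eq:t} we have $\tau^*=\tau^{-1}+O(\eta)$, so the off-diagonal entries of $\tau$ are $O(\eta)$. Thus $\|\Psi(\tau)\|\ll\eta$. The map $m^{2s}\Psi(\tau)$ preserves $\overline L$ and sends a set of generators to vectors of Euclidean norm $O(\Lambda^{8g(n+2)}\eta)$. By \eqref{eq:Lambda} and Lemma \ref{lem:gap},
$$
\Lambda^{8g(n+2)}\eta\,\Pi^g\le\Lambda^{g(8n+7-9\cdot2^n)}\le\Lambda^{-1}.
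$$
The second bound in \eqref{eq:minima} now forces $\Psi(\tau)=0$. So $\tau$ is semisimple, which proves the claim.

The elements $\tau$ arising in this way generate an abelian torsion subgroup of $\GL_s(\BQ)$. The order of such a group is bounded in terms of $s$. Hence each list belongs to $O(1)$ matrices $t$.
\end{proof}

\subsection{Amplification}

Consider the primes $p\in[\Lambda,2\Lambda]$ which split completely in $F$ and do not divide the discriminant of $(\cdot,\cdot)$ on $L_0$. By Lemmata \ref{lem:gap} and \ref{lem:V0} the last condition excludes $O(1)$ primes. Choose one prime $\Fp$ of $F$ above each such $p$ and call the resulting set $\CP$. It is disjoint from $S$, and by Chebotarev's theorem
$$
|\CP|\asymp\frac\Lambda{\log\Lambda}.
$$
For $\Fp\in\CP$ we have $L_\Fp=L_{0,\Fp}\oplus L_{1,\Fp}$, where $L_{0,\Fp}$ and $L_{1,\Fp}=L_\Fp\cap V_{1,\Fp}$ are unimodular.

Put $\CT=H_\infty B(z,\eta)\subset\BD$ and $\CB=H(\BA_f)U/U\subset\CG$. For an $H(F)$-invariant subset $\mathcal A\subseteq\CG$ we write
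$$
\mu(\mathcal A)=\int_{H(F)\backslash(\CT\times\mathcal A)}|f|^2.
$$
For small $\eta$ the set $B(z,\eta)\times\{U\}$ injects into $X$. Therefore
\begin{equation}\label{eq:ball}
\int_{B(x,\eta)}|f|^2\le\mu(\CB).
\end{equation}

For $\Fp\in\CP$ we have $\CB=\CB^\Fp\times\CX(V_{0,\Fp})$ inside $\CG=\CG^\Fp\times\CX(V_\Fp)$. Let $\CS_\Fp$ be the set of elements of $\CG$ at distance at most $2$ from $\CB$ in the neighbour graph at $\Fp$. For $y\in\CS_\Fp$ there is $h\in H(\BA_f)$ with $p^2hL\subseteq L_y\subseteq p^{-2}hL$. So for $\Fp,\Fq\in\CP$ above $p,q$ and $\gamma\in G(F)$ we have
\begin{equation}\label{eq:overlap}
\gamma(\CT\times\CS_\Fp)\cap(\CT\times\CS_\Fq)\ne\emptyset\quad\Longrightarrow\quad\gamma\in\CR(p^2q^2).
\end{equation}
Taking $\Fq=\Fp$ and using Proposition \ref{prop:returns}, we see that the local isometry
\begin{equation}\label{eq:cover}
H(F)\backslash(\CT\times\CS_\Fp)\longrightarrow X
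\end{equation}
has fibres of size $O(1)$. In particular $\mu(\CS_\Fp)\ll1$.

Let $\gamma$ run through the sets $\CR(p^2q^2)$ with $\Fq\in\CP$. By Proposition \ref{prop:returns} this produces $O(\Lambda)$ lattices $\gamma^{-1}L_{1,\Fp}$ in $\CX(V_{1,\Fp})$. Let $\CE_\Fp$ consist of those elements of $\CS_\Fp\setminus\CB$ whose component at $\Fp$ is the direct sum of a lattice in $\CX(V_{0,\Fp})$ and one of these lattices. Put $\CS'_\Fp=\CS_\Fp\setminus(\CB\cup\CE_\Fp)$. We apply Proposition \ref{prop:local} with $\Gamma=H(F)$, $Y=\CT\times\CB^\Fp$ and $\phi=f$. It gives
\begin{equation}\label{eq:oneprime}
\mu(\CB)\ll\mu(\CS'_\Fp)+\Lambda^{-1}\mu(\CE_\Fp)\ll\mu(\CS'_\Fp)+\Lambda^{-1}.
\end{equation}

The images in $X$ of the sets $\CT\times\CS'_\Fp$ are pairwise disjoint. Indeed, suppose that $\gamma\in G(F)$ carries a point $(\zeta,y)\in\CT\times\CS_\Fp$ into $\CT\times\CS_\Fq$ with $\Fq\ne\Fp$. Then the component of $\gamma y$ at $\Fp$ has the form $x_0\oplus L_{1,\Fp}$. By \eqref{eq:overlap} and Proposition \ref{prop:returns} the component of $y$ is $\gamma^{-1}x_0\oplus\gamma^{-1}L_{1,\Fp}$ with $\gamma^{-1}x_0\in\CX(V_{0,\Fp})$. Hence $y\in\CB\cup\CE_\Fp$.

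As the maps \eqref{eq:cover} have bounded fibres and $f$ has norm $1$, it follows that
$$
\sum_{\Fp\in\CP}\mu(\CS'_\Fp)\ll1.
$$
Averaging \eqref{eq:oneprime} over $\CP$ and using \eqref{eq:ball} and \eqref{eq:Lambda}, we obtain
$$
\int_{B(x,\eta)}|f|^2\ll\frac1{|\CP|}+\frac1\Lambda\ll\frac{\log\Lambda}\Lambda\ll\eta^{4\delta}\log\frac2\eta.
$$
This proves Theorem \ref{thm:mass}, and with it Theorem \ref{thm:sup} and Corollary \ref{cor:main}.

\end{document}
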